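\documentclass[11pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=3.2cm]{geometry}
\usepackage[all]{xy}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\BSO}{\mathbf{BSO}}
\newcommand{\bd}{\mathbf d}
\newcommand{\be}{\mathbf e}
\newcommand{\cM}{\mathcal M}
\newcommand{\Th}{\mathbf{Th}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\nin}{\noindent}

\begin{document}

\title[Twisted bordism and complete intersections]
{Twisted bordism, power maps and the Sullivan conjecture for complete intersections}
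\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study complete intersections as cycles in the twisted bordism groups of complex projective space. The Sullivan conjecture predicts that a complete intersection of complex dimension $n\ge 3$ is determined up to diffeomorphism by its total degree, Pontrjagin classes and Euler characteristic. We prove the conjecture for $n\le 11$. We also prove it in all dimensions under a condition on the total degree, which holds for instance when the total degree has no sixth power factor. The main step shows that, at a prime $p$, the parts of the degrees prime to $p$ act on the twisted bordism class through K-theory.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By an observation of Thom, the diffeomorphism type of a smooth complete intersection $X_n(\bd)\subset\CP^{n+k}$ depends only on its complex dimension $n$ and its multidegree $\bd=(d_1,\dots,d_k)$. The product $d=d_1\cdots d_k$ is called the total degree. If $x$ denotes the hyperplane class, then the total Pontrjagin class is
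\begin{equation}\label{pont}
p(X_n(\bd))=(1+x^2)^{n+k+1}\prod_{i=1}^k(1+d_i^2x^2)^{-1}.
\end{equation}
The \emph{Sullivan data} of $X_n(\bd)$ consist of the total degree, the coefficients of $x^{2i}$ in (\ref{pont}) for $2i\le n$, and the Euler characteristic. Many different multidegrees share the same Sullivan data. The following statement is known as the Sullivan conjecture (see \cite{CN}).

\vspace{2mm}
\nin{\bf Conjecture.} {\em Two complete intersections of dimension $n\ge3$ with the same Sullivan data are diffeomorphic.}
\vspace{2mm}

For $n=3$ this follows from the work of Wall \cite{Wall} and Jupp \cite{Jupp}. For $n=4$ it was proved up to homeomorphism by Fang and Klaus \cite{FK}, and in full by Crowley and Nagy \cite{CN}. Fang and Wang \cite{FW} proved it up to homeomorphism for $n=5,6,7$. In arbitrary dimension, Kreck and Traving (\cite[Theorem A]{Kreck}, \cite{Traving}) proved it when $d$ is highly divisible, namely when the $p$-adic valuation of $d$ satisfies
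\[
v_p(d)\ge \frac{2n+1}{2(p-1)}+1\qquad\text{for all primes $p$ with } p(p-1)\le n+1 .
\]
Baraglia \cite{Bar} showed that the $\alpha$-invariant of a spin complete intersection depends only on its Sullivan data. As far as we know, the conjecture has been open in every dimension $n\ge5$.

We write cycles as in the treatment of twisted K-homology by Wang \cite{Wang}. There a cycle is a manifold together with a homotopy $\eta$ in a square
\begin{equation}\label{square}
\vcenter{\xymatrix{M\ar[d]_{\iota}\ar[r]^{\nu_M}&\BSO\ar@{=>}[dl]_{\eta}\ar[d]^{\kappa}\\ Y\ar[r]_{\alpha}&K,}}
\end{equation}
with $K=K(\ZZ,3)$ and $\kappa=W_3$. Bordism classes of cycles are identified with stable homotopy classes in a twisted Thom spectrum. These are turned by duality into sections of a bundle of spectra, and are compared with K-theory. We use cycles of this form with $Y$ a projective space and with $\kappa$ the identity or a Postnikov section. For a Postnikov section, Kreck's modified surgery \cite{Kreck} reduces the conjecture to an equality of bordism classes. The section dual to $X_n(\bd)$ is a product of the power maps $z\mapsto z^{d_i}$. This description of complete intersections is due to Crowley and Nagy \cite{CN}, who build on Brumfiel and Madsen \cite{BM}.

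For a prime $p$, let $j_p$ be the least integer $j\ge0$ with $p^j(p-1)>n$. We can now state our result.

\vspace{3mm}
\nin{\bf Main Theorem} (Cf. Theorems \ref{all} and \ref{eleven}). {\em Let $n\ge4$, and let $X_n(\bd)$ and $X_n(\bd')$ have the same Sullivan data. They are diffeomorphic if $n\le 11$. For arbitrary $n$, they are diffeomorphic if every prime $p$ with $p(p-1)\le n$ satisfies at least one of the following conditions:
\begin{enumerate}
\item[(a)] the non-zero numbers among the $v_p(d_i)$ and among the $v_p(d_i')$ agree up to order;
\item[(b)] $v_p(d)\le 2j_p+1$;
\item[(c)] $v_p(d)>(n+1)/(p-1)$.
\end{enumerate}
In particular, the Sullivan conjecture holds in every dimension when the total degree is not divisible by the sixth power of a prime.}
\vspace{3mm}

We remark that this does not settle the conjecture in full. For $n\ge12$ it leaves open the case in which, for some prime $p$, the valuations differ and $2j_p+2\le v_p(d)\le(n+1)/(p-1)$. Condition (c) is treated by the Adams filtration argument of Kreck and Traving. Conditions (a) and (b) are new, and they cover the total degrees of low divisibility, which that argument does not reach.

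In Section \ref{sec:review} we collect the results that we quote. In Section \ref{sec:power} we show that power maps of degree prime to $p$ define homomorphisms on $K^0(\CP^n)$ which depend continuously on the degree. From this we deduce that, under condition (a), the two dual sections agree at $p$ (Theorem \ref{units}). Power maps of line bundles were used by Adams \cite{Adams} in the study of his conjecture. The continuity is in the spirit of Sullivan \cite{Sul}, and the additivity is related to the infinite loop form of the Adams conjecture \cite{Fr}. We give direct proofs of both.

In Section \ref{sec:diff} we define a difference class whose vanishing gives a diffeomorphism, and we estimate its Adams filtration. In Section \ref{sec:val} we prove that (b) implies (a). The Main Theorem is proved in Section \ref{sec:main}, and Section \ref{sec:final} gives examples.

\section{Review of twisted bordism and complete intersections}\label{sec:review}

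All virtual bundles are oriented and are normalized to have rank zero. We write $L$ for the hyperplane bundle, $\nu_0$ for the stable normal bundle of $\CP^n$, and $q:\CP^n\to S^{2n}$ for the collapse onto the top cell. For a multidegree $\bd$, put
\[
\xi_\bd=\sum_{i=1}^k(L^{d_i}-L),\qquad \nu_\bd=\sum_{i=1}^kL^{d_i}-(n+k+1)L .
\]
On $\CP^n$ we have $\nu_\bd=\nu_0+\xi_\bd$.

\begin{definition}
Let $\kappa:\BSO\to K$ and $\alpha:Y\to K$ be maps. A \emph{cycle} over $(Y,\alpha)$ is a triple $(M,\iota,\eta)$ as in (\ref{square}), where $M$ is a closed oriented manifold with stable normal bundle $\nu_M$. The bordism group of such cycles is denoted by $\Omega^\kappa_*(Y,\alpha)$.
\end{definition}

We shall use the following five results.

\begin{enumerate}
\item[(I)] ({\bf Pontrjagin--Thom isomorphism}) The pair $(\iota,\eta)$ is a lift of $\nu_M$ to the homotopy pull-back $B$ of $\alpha$ and $\kappa$, and $\Omega_*^\kappa(Y,\alpha)$ is the homotopy of the Thom spectrum of $B\to\BSO$. See \cite[Section 4]{Wang} for $\kappa=W_3$ and \cite[Chapter II]{Stong} in general. If $\kappa$ is the identity, then $\alpha$ is a virtual bundle $\nu$ and the group is $\pi_*(Y^\nu)$.

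\item[(II)] ({\bf Duality} \cite{At}) For a virtual bundle $\xi$ on a finite connected complex $Y$, let $\Gamma(Y;\xi)=[Y^{-\xi},S^0]$. This is the group of homotopy classes of sections of the bundle of sphere spectra $S^\xi$. Sections can be multiplied, and each has a degree on the fibres. A section $\theta$ induces maps
\[
\theta_*:Y^\nu\longrightarrow Y^{\nu+\xi},
\]
which multiply homology by $\deg\theta$ under the Thom isomorphisms. The assignment $\theta\mapsto\theta_*[\CP^n]$ is an isomorphism
\[
\Gamma(\CP^n;\xi)\cong\pi_{2n}\bigl((\CP^n)^{\nu_0+\xi}\bigr).
\]
A fibrewise proper smooth map $f:V_0\to V_1$ between bundles of equal rank defines an element of $\Gamma(\CP^n;V_1-V_0)$. Its dual cycle is the preimage of any section of $V_1$ transverse to $f$.

\item[(III)] ({\bf Modified surgery} \cite[Proposition 10]{Kreck}; see also \cite[Section 2]{CN}) Let $n\ge3$, let $\kappa_n$ be the Postnikov section of $\BSO$ retaining the homotopy groups up to degree $n$, and let $\alpha=\kappa_n\circ\nu_\bd$ on $\CP^\infty$. Suppose that $X_n(\bd)$ and $X_n(\bd')$ have the same total degree and Euler characteristic. Suppose also that they can be made into cycles, with $\iota$ classifying the hyperplane bundle, which are equal in $\Omega^{\kappa_n}_{2n}(\CP^\infty,\alpha)$. Then they are diffeomorphic.

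In Kreck's terms, $B=\CP^\infty\times BO\langle n+1\rangle$ is the normal $(n-1)$-type, and such cycles are normal $(n-1)$-smoothings by the Lefschetz theorem.

\item[(IV)] ({\bf KO-theory of $\CP^n$} \cite{Fujii}) We have $\widetilde{KO}{}^{-1}(\CP^n)=0$. Hence an oriented isomorphism between virtual bundles on $\CP^n$ is unique up to homotopy, both integrally and after localization at a prime. The group $\widetilde{KO}{}^0(\CP^n)$ is torsion free unless $n\equiv1 \pmod 4$. In that case its torsion subgroup is the image under $q^*$ of $\widetilde{KO}{}^0(S^{2n})=\ZZ/2$.

\item[(V)] ({\bf Stable stems} \cite[Sections 3.4 and 4.4, Appendix A3]{Rav}) For $p$ odd, the $p$-primary part of $\pi^S_{2i}$ is zero for $0<i<p(p-1)-1$, and is $\ZZ/p$ for $i=p(p-1)-1$. For $i>0$, the group $\Ext^{s,s+2i}(\FF_p,\FF_p)$ over the Steenrod algebra vanishes in each of these cases:
\begin{enumerate}
\item[(i)] $s\le1$;
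\item[(ii)] $s>(i+1)/(p-1)$;
\item[(iii)] $p=2$, $i\le7$ and $s\ge8$;
\item[(iv)] $p=2$, $i\le11$ and $s\ge11$.
\end{enumerate}
Cases (ii) and (iii) follow from the vanishing theorem \cite[Theorem 3.4.5]{Rav}. Case (iv) needs in addition the tabulated values $\Ext^{11,31}=\Ext^{11,33}=0$.
\end{enumerate}

Let $E$ be a complex line bundle over $Y$, and identify $E^{-1}$ with $\bar E$. For an integer $u\neq0$, consider the fibrewise map $E\to E^u$ given by $z\mapsto z^{\otimes u}$ if $u>0$ and by $z\mapsto\bar z^{\otimes|u|}$ if $u<0$. It defines a section $\theta_u(E)\in\Gamma(Y;E^u-E)$ of degree $u$, and
\begin{equation}\label{compose}
\theta_{uw}(E)=\theta_w(E^u)\,\theta_u(E).
\end{equation}
Put $\theta_\bd=\prod_i\theta_{d_i}(L)\in\Gamma(\CP^n;\xi_\bd)$.

\begin{proposition}[Cf. \cite{CN}]\label{model}
The cycle dual to $\theta_\bd$ is $X_n(\bd)$, with a map to $\CP^n$ that pulls $L$ back to the hyperplane bundle.
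\end{proposition}

\begin{proof}
Use coordinates $[y_0:\dots:y_n:z_1:\dots:z_k]$ on $\CP^{n+k}$. The open set $y\ne0$ is the total space of $kL$ over $\CP^n$. Each $L^{d_i}$ is generated by its sections. So, by Sard's theorem, there are forms $f_i(y)$ of degree $d_i$ such that the section $(f_i)$ is transverse to $(z_i)\mapsto(z_i^{d_i})$. Its preimage is given by the equations $z_i^{d_i}=f_i(y)$, which have no solution with $y=0$. It is therefore a smooth complete intersection of multidegree $\bd$.
\end{proof}

We denote this class by $[X_n(\bd)]\in\pi_{2n}((\CP^n)^{\nu_\bd})$.

For the rest of the paper, $n\ge4$ and $\bd,\bd'$ are multidegrees with the same Sullivan data. Adding a degree $1$ changes neither $X_n(\bd)$ nor $\theta_\bd$, so we assume that both have length $k$. By (\ref{pont}) and Newton's identities,
\begin{equation}\label{moments}
\prod_i d_i=\prod_i d_i',\qquad \sum_i d_i^{\,r}=\sum_i (d_i')^r\quad\text{for $r$ even, } 0\le r\le n .
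\end{equation}
We say that \emph{the valuations agree at $p$} if the lists $(v_p(d_i))$ and $(v_p(d_i'))$ are equal up to order. This is condition (a).

Given $p$, let $g$ be a positive primitive root modulo $p^2$ if $p$ is odd, and let $g=5$ if $p=2$. The numbers $\pm g^a$, $a\ge0$, are dense in $\ZZ_p^\times$.

\section{Power maps and K-theory}\label{sec:power}

Fix a prime $p$. After localization at $p$, Thom spectra and the groups $\Gamma(Y;\xi)$ depend only on the map $\xi:Y\to\BSO_{(p)}$, and they are defined for every such map.

\begin{definition}
For a finite connected complex $Y$, consider pairs $(\xi,\theta)$ with $\xi:Y\to\BSO_{(p)}$ and $\theta\in\Gamma(Y;\xi)_{(p)}$. Two pairs are equivalent if some homotopy from $\xi$ to $\xi'$ carries $\theta$ to $\theta'$. The classes $[\xi,\theta]$ form a commutative monoid $\cM(Y)$ under Whitney sum and product of sections. The classes of degree one form a group $U(Y)$.
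\end{definition}

A section of degree one is an oriented trivialization of the $p$-local spherical fibration of $\xi$. Thus $U(Y)=[Y,(G/O)_{(p)}]$. Since $G/O$ is an infinite loop space under Whitney sum \cite{BV}, $U$ is the degree zero part of a reduced cohomology theory, and $U(Y)$ is a finitely generated $\ZZ_{(p)}$-module. We write $U(Y)$ additively, and we write $a\cdot\Theta$ for its action on $\cM(Y)$.

For a line bundle $E$ and an integer $u$ prime to $p$, define
\[
a_u(E)=[E^u-E,\ u^{-1}\theta_u(E)]\in U(Y).
\]
This class is natural in $E$, and
\begin{equation}\label{cocycle}
a_{uw}(E)=a_u(E)+a_w(E^u),\qquad a_{-1}(E)=0 .
\end{equation}
The first identity is (\ref{compose}). For the second, conjugation $E\to\bar E$ is an isomorphism of real bundles which reverses orientation. After composing it with a reflection in a trivial line, we obtain an oriented isomorphism from $(\bar E-E,\theta_{-1}(E))$ to $(0,-1)$. It follows from (\ref{cocycle}) that
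\begin{equation}\label{even}
a_u(\bar E)=a_{-u}(E)=a_u(E).
\end{equation}

Write $K^0(\CP^n)=\ZZ[L^{\pm1}]/(T^{n+1})$, where $T=L-1$.

\begin{lemma}\label{linear}
There is a homomorphism
\[
A_u:K^0(\CP^n)\longrightarrow U(\CP^n),\qquad A_u(L^m)=a_u(L^m)\quad(m\in\ZZ).
\]
If $n$ is odd, then $A_u(T^n)=q^*[0,1+\epsilon]$ for some $\epsilon\in(\pi_{2n}^S)_{(p)}$ with $2\epsilon=0$.
\end{lemma}

\begin{proof}
Define $A_u$ first on $\ZZ[L^{\pm1}]$. On $(\CP^n)^r$, let $L_i$ be the hyperplane bundle of the $i$-th factor, and consider
\[
C_r=\sum_{I\subset\{1,\dots,r\}}(-1)^{r-|I|}\,a_u\Bigl(\bigotimes_{i\in I}L_i\Bigr).
\]
This class vanishes when any one coordinate is fixed at the base point. By the stable splitting of a product, it comes from a unique class on the smash power $(\CP^n)^{\wedge r}$.

Let $[t]:\CP^n\to\CP^n$ classify $L^t$. The pull-back of $C_r$ along $([t_1],\dots,[t_r])$ is $A_u\bigl(\prod_i(L^{t_i}-1)\bigr)$. For $r=n+1$ it vanishes, because the smash power is $(2n+1)$-connected. These products span the ideal $(T^{n+1})$ additively, which proves the first claim.

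For $r=n$, the diagonal $\CP^n\to(\CP^n)^{\wedge n}$ deforms into the bottom cell $(\CP^1)^{\wedge n}=S^{2n}$. It has degree one there, since $x_1\cdots x_n$ pulls back to $x^n$. Hence $A_u(T^n)=q^*\omega$, where $\omega\in U(S^{2n})$ is the restriction of $C_n$.

Let $n$ be odd. Conjugation in all the factors has degree $-1$ on $S^{2n}$, and it fixes $\omega$ by (\ref{even}). So $2\omega=0$. The bundle underlying $\omega$ is $(u^n-1)$ times the realification of the Bott class. It is zero at $p$: the group $\pi_{2n}(\BSO)$ is killed by $2$, and $u$ is odd if $p=2$. Hence $\omega=[0,1+\epsilon]$ for some $\epsilon$. Finally $\pi_{2n}(SO)=0$, so $(\pi_{2n}^S)_{(p)}\to U(S^{2n})$ is injective and $2\epsilon=0$.
\end{proof}

In terms of Adams operations, (\ref{cocycle}) and (\ref{even}) read
\begin{equation}\label{rules}
A_{uw}=A_u+A_w\circ\psi^u,\qquad A_{-u}=A_u,\qquad A_u(\bar y)=A_u(y).
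\end{equation}

\begin{lemma}\label{cont}
For every $e\ge1$ there is $N$ such that $A_u-A_{u'}$ takes values in $p^eU(\CP^n)$ whenever $u\equiv u'\pmod{p^N}$.
\end{lemma}

\begin{proof}
\nin{\bf Step 1.} Let $Q=p^{2e(n+1)}$, and let $Z=S^{2n+1}/C_Q$ be the circle bundle of $L^Q$. We claim that the kernel of $U(\CP^n)\to U(Z)$ lies in $p^eU(\CP^n)$.

An element of the kernel is pulled back from the Thom space $\Th(L^Q)$ along the zero section. The zero section factors through the power maps
\[
\Th(L)\longrightarrow\Th(L^p)\longrightarrow\cdots\longrightarrow\Th(L^Q).
\]
Each of these spaces has one cell in each of the dimensions $2,4,\dots,2n+2$, and each map has degree $p$ on each cell. Consider the theory $U$ with coefficients in $\ZZ/p^e$. Its coefficient groups are killed by $p^{2e}$, so a composite of $2e$ of these maps raises the skeletal filtration. The composite of all $2e(n+1)$ maps therefore induces zero. So our element vanishes with coefficients in $\ZZ/p^e$, which means that it is divisible by $p^e$.

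\vspace{2mm}
\nin{\bf Step 2.} We show that $a_w(L)$ vanishes on $Z$ when $w$ is $p$-adically close to $1$.

Let $w=1+cQ$. Over $Z$, both $L$ and $L^w$ are associated with one faithful character $\chi$ of $C_Q$, and $\theta_w(L)$ is associated with an equivariant self-map of $S^\chi$. This map has degree $w$, and it has degree $1$ on the fixed set of each non-trivial subgroup. The equivariant stable $0$-stem is the Burnside ring, and its elements are determined by these degrees \cite[Chapter 8]{tD}. So the map represents $1+c[C_Q]$.

Let $\tau\in\Gamma(Z;0)$ be the image of $[C_Q]$, which has degree $Q$. Then
\[
\theta_w(L)|_Z=w+c(\tau-Q).
\]
The element $\tau-Q$ lies in the reduced stable cohomotopy group $\tilde\pi^0(Z)$, which is finite. If $c$ is divisible by a large power of $p$, then $c(\tau-Q)$ vanishes at $p$, and $a_w(L)|_Z=0$.

\vspace{2mm}
\nin{\bf Step 3.} Since $A_w(L^m)=[m]^*a_w(L)$, Steps 1 and 2 give $N$ such that $A_w\equiv0\pmod{p^e}$ for $w\equiv1\pmod{p^N}$. We have $\psi^uL^m=\sum_i\binom{um}{i}T^i$. So, after increasing $N$, we also have $\psi^u\equiv\psi^{u'}\pmod{p^e}$ for $u\equiv u'\pmod{p^N}$. Choose $w$ with $uw\equiv1\pmod{p^N}$. By (\ref{rules}),
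\[
A_u\equiv-A_w\circ\psi^u\equiv-A_w\circ\psi^{u'}\equiv A_{u'}\pmod{p^e}.\qedhere
\]
\end{proof}

\begin{theorem}\label{units}
If the valuations agree at $p$, then $[\xi_\bd,\theta_\bd]=[\xi_{\bd'},\theta_{\bd'}]$ in $\cM(\CP^n)$.
\end{theorem}

\begin{proof}
After reordering, write $d_i=m_iu_i$ and $d_i'=m_iu_i'$, where $m_i$ is a power of $p$ and $u_i,u_i'$ are prime to $p$. Then $\prod u_i=\prod u_i'$, and (\ref{compose}) gives
\[
[\xi_\bd,\theta_\bd]=\delta\cdot[\xi_{\bd'},\theta_{\bd'}],\qquad
\delta=\sum_i(A_{u_i}-A_{u_i'})(L^{m_i}).
\]
Put $\hat K=K^0(\CP^n)\otimes\ZZ_p$ and $\hat U=U(\CP^n)\otimes\ZZ_p$, and extend $A_g$ linearly. The map $U(\CP^n)\to\hat U$ is injective.

We pair $\hat K$ with polynomials $h(t)$ of degree at most $n$ by $\langle L^m,h\rangle=h(m)$. Then
\begin{equation}\label{expand}
y=\sum_{i=0}^n\Bigl\langle y,\binom ti\Bigr\rangle T^i\qquad(y\in\hat K).
\end{equation}
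In particular, $y+\bar y=0$ if and only if $y$ annihilates the even polynomials.

\vspace{2mm}
\nin{\bf Step 1.} There is $\rho\in\hat K$ with $\delta=A_g(\rho)$ and $\rho+\bar\rho=0$.

For each $N$ choose $b_i,b_i'\ge0$ with $u_i\equiv\pm g^{b_i}$ and $u_i'\equiv\pm g^{b_i'}$ modulo $p^N$. Put
\[
\rho_N=\sum_i\Bigl(\sum_{0\le b<b_i}L^{m_ig^b}-\sum_{0\le b<b_i'}L^{m_ig^b}\Bigr).
\]
By (\ref{rules}), $A_g(\rho_N)=\sum_i(A_{g^{b_i}}-A_{g^{b_i'}})(L^{m_i})$. This tends to $\delta$ by Lemma \ref{cont}. For even $r$ with $0<r\le n$, we obtain from (\ref{moments})
\[
\langle\rho_N,t^r\rangle=\sum_i m_i^r\,\frac{g^{rb_i}-g^{rb_i'}}{g^r-1}\ \longrightarrow\ \frac{\sum_i d_i^{\,r}-\sum_i(d_i')^r}{g^r-1}=0 .
\]
The integer $\beta=\langle\rho_N,1\rangle=\sum b_i-\sum b_i'$ satisfies $g^\beta\equiv\pm1\pmod{p^N}$, so it also tends to $0$ in $\ZZ_p$. As $\hat K$ is compact, the $\rho_N$ have a limit point $\rho$, and it has the required properties.

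\vspace{2mm}
\nin{\bf Step 2.} If $p$ is odd, or if $p=2$ and $d$ is odd, then $\delta=0$.

It is enough to show that $\rho=2y$ for some $y\in\hat K$. For then $\bar y=-y$, so $\rho=y-\bar y$ and $A_g(\rho)=0$ by (\ref{rules}). For odd $p$ there is nothing to prove.

Let $p=2$ and let $d$ be odd. Then $\rho_N$ is an integral combination of the $L^t$ with $t\equiv1\pmod4$. Choose $a$ with $2^{a-1}\le n<2^a$. For $i\le n$, the parity of $\binom ti$ depends only on $t$ modulo $2^a$. For $t\equiv1\pmod 4$, this residue is determined by $z=(t^2-1)/8$ modulo $2^{a-2}$. Every $\FF_2$-valued function of $z$ modulo $2^{a-2}$ is a sum of functions $\binom zb$ with $b<2^{a-2}$.

So there is an even polynomial $h(t)$ of degree less than $2^{a-1}$ with $h(t)\equiv\binom ti\pmod2$ for all $t\equiv1\pmod4$. Passing to the limit gives $\langle\rho,\binom ti\rangle\equiv\langle\rho,h\rangle=0\pmod 2$. By (\ref{expand}), $\rho$ is divisible by $2$.

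\vspace{2mm}
\nin{\bf Step 3.} If $p=2$ and $d$ is even, then $\delta$ fixes $[\xi_{\bd'},\theta_{\bd'}]$.

If $n=2m$, then $\hat K$ has the basis $L^{-m},\dots,L^m$. So $\rho=y-\bar y$ for some $y$, and $\delta=0$.

If $n=2m+1$, we add the basis element $T^n$, whose conjugate is $-T^n$. Then $\rho=y-\bar y+\lambda T^n$ with $\lambda\in\ZZ_2$. By Lemma \ref{linear}, either $\delta=0$ or $\delta=q^*[0,1+\epsilon]$ with $2\epsilon=0$. In the second case $\delta$ adds $(q^*\epsilon)\theta_{\bd'}$ to $\theta_{\bd'}$. This section is supported in a disc in the top cell, over which $\theta_{\bd'}$ is homotopic to the constant $d$. It is therefore the image of $d\epsilon=0$.
\end{proof}

\section{The difference class}\label{sec:diff}

The classes $[X_n(\bd)]$ and $[X_n(\bd')]$ are defined with different twistings, so we first place them in one group.

By (\ref{moments}), the difference $\nu_{\bd'}-\nu_\bd$ is a torsion element of $\widetilde{KO}{}^0(\CP^n)$. By (IV) it equals $q^*\zeta$ with $2\zeta=0$, and we take $\zeta=0$ when the difference vanishes. If $\zeta\ne0$, then $n\equiv1\pmod4$. In this case $d$ is even, since otherwise Theorem \ref{units} would apply at the prime $2$.

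Let $W=\CP^n\vee S^{2n}$, with the twisting $\nu_W=\nu_\bd\vee\zeta$. Let $\pi:W\to\CP^n$ be the retraction, $i_0:\CP^n\to W$ the inclusion, and $i_1:\CP^n\to W$ the map which pinches off a sphere from the top cell. Then $i_0^*\nu_W=\nu_\bd$ and $i_1^*\nu_W\cong\nu_{\bd'}$, and the isomorphism is unique by (IV).

We define classes $\sigma_m\in\pi_{2n}(W^{\nu_W})$ as follows.
\begin{enumerate}
\item If $\zeta=0$, let $\sigma_1$ be the cycle $S^{2n}\subset W$ with the bounding framing, and put $\sigma_m=m\sigma_1$.
\item If $\zeta\ne0$, a map $S^{2n}\to S^{2n}\subset W$ of degree two pulls $\zeta$ back to a trivial bundle. As $\pi_{2n}(SO)=0$, it defines a unique cycle $\sigma_2$. For even $m$ put $\sigma_m=(m/2)\sigma_2$.
\end{enumerate}

\begin{definition}
The \emph{difference class} is
\[
\Delta=(i_1)_*[X_n(\bd')]-(i_0)_*[X_n(\bd)]-\sigma_d\ \in\ \pi_{2n}(W^{\nu_W}).
\]
Its localization at $p$ is denoted by $\Delta_{(p)}$.
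\end{definition}

\begin{proposition}\label{diff}
\begin{enumerate}
\item The Hurewicz image of $\Delta$ is zero.
\item If $\Delta=0$, then $X_n(\bd)$ and $X_n(\bd')$ are diffeomorphic.
\item If the valuations agree at $p$, then $\Delta_{(p)}=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
In $H_{2n}(W)=\ZZ\oplus\ZZ$ the three terms of $\Delta$ have images $(d,d)$, $(d,0)$ and $(0,d)$. This proves (1).

Let $B$ be the homotopy pull-back in (III). The map $\kappa_n\circ\zeta$ is null-homotopic, so $\nu_W$ lifts to a map $W\to B$ covering $W\to\CP^n\subset\CP^\infty$. If $\zeta=0$, we take the lift to be constant on the sphere. We obtain a homomorphism
\[
\pi_{2n}(W^{\nu_W})\longrightarrow\Omega_{2n}^{\kappa_n}(\CP^\infty,\alpha).
\]
It kills $\sigma_d$. This is clear if $\zeta=0$. If $\zeta\neq0$, the sphere representing $\sigma_2$ maps to $2\zeta=0$ in $\pi_{2n}(B)\cong\pi_{2n}(\BSO)$. Its structure then comes from a stable framing of $S^{2n}$, which bounds since $\pi_{2n}(SO)=0$. So $\Delta=0$ implies that the two complete intersections are bordant cycles. By Proposition \ref{model} we may apply (III), which proves (2).

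In (3), the map $\zeta$ is null-homotopic in $\BSO_{(p)}$. For odd $p$ this holds because $2\zeta=0$, and for $p=2$ Theorem \ref{units} gives $\zeta=0$. Hence, at $p$, we have $\nu_W=\pi^*\nu_\bd$ and
\[
W^{\nu_W}\simeq(\CP^n)^{\nu_\bd}\vee S^{2n},
\]
with first projection $\pi_*$. The second component of $\Delta_{(p)}$ vanishes by (1). We have $\pi_*\sigma_d=0$, by the choice of framing if $\zeta=0$ and because $\pi_{2n}(SO)=0$ otherwise. Since $\pi i_1$ is homotopic to the identity,
\[
\pi_*\Delta_{(p)}=[X_n(\bd')]-[X_n(\bd)],
\]
where the twistings are identified by a $p$-local isomorphism. By (IV) this isomorphism is the one provided by Theorem \ref{units}, so the difference is zero.
\end{proof}

Call $\be=(e_1,\dots,e_k)$ a \emph{common factor at $p$} if each $e_i$ is a power of $p$ dividing both $d_i$ and $d_i'$, for some ordering of the degrees. Put $e=\prod e_i$. For $p=2$ we also require that $d/e$ be even. We pull back $\xi_\be$ and $\theta_\be$ to $W$ by $\pi$.

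\begin{lemma}\label{factor}
If $\be$ is a common factor at $p$, then $\Delta=(\theta_\be)_*\tilde\Delta$ for a class $\tilde\Delta\in\pi_{2n}(W^{\nu_W-\xi_\be})$ with zero Hurewicz image.
\end{lemma}

\begin{proof}
By (\ref{compose}) we have $\theta_\bd=\theta_\be\tilde\theta$ and $\theta_{\bd'}=\theta_\be\tilde\theta'$, where $\tilde\theta=\prod\theta_{d_i/e_i}(L^{e_i})$ and $\tilde\theta'$ is defined in the same way. Both have degree $d/e$, which is even if $\zeta\neq0$. Their twistings differ by $q^*\zeta$. So we can define $\tilde\Delta$ by the same formula as $\Delta$, using the cycles dual to $\tilde\theta'$ and $\tilde\theta$ and the class $\sigma_{d/e}$. Its Hurewicz image is zero as before.

The map $(\theta_\be)_*$ commutes with $(i_0)_*$ and $(i_1)_*$, since $\pi i_0$ and $\pi i_1$ are homotopic to the identity and the bundle isomorphisms are unique. Over the sphere, $\theta_\be$ is constant of degree $e$, so it sends $\sigma_{d/e}$ to $\sigma_d$.
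\end{proof}

\begin{lemma}\label{ext}
Let $\nu$ be any virtual bundle on $W$, and let $z\in\pi_{2n}(W^\nu)_{(p)}$ be non-zero with zero Hurewicz image. If $s$ is the exact mod $p$ Adams filtration of $z$, then $\Ext^{s,s+2i}(\FF_p,\FF_p)\ne0$ for some $1\le i\le n$.
\end{lemma}

\begin{proof}
The spectrum $W^\nu$ is finite, so $s$ is finite. Its cells lie in the even dimensions from $0$ to $2n$. Consider the collapse $W^\nu\to S^{2n}\vee S^{2n}$ onto the top cells. Suppose that all the listed groups vanish. Then the long exact sequences of the skeletal filtration show that the collapse is injective on $E_2^{s,s+2n}$ of the Adams spectral sequence. No differential hits this group for the wedge of spheres. Hence $z$ has non-zero image in $\pi_{2n}(S^{2n}\vee S^{2n})_{(p)}$. This image is the Hurewicz image of $z$, a contradiction.
\end{proof}

\begin{proposition}\label{filt}
\begin{enumerate}
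\item If $p(p-1)>n$, then $\Delta_{(p)}=0$.
\item The Adams filtration of $\Delta_{(p)}$ is at least $v_p(d)$.
\item If $\be$ is a common factor at $p$, then this filtration is at least $v_p(e)+2$.
\end{enumerate}
\end{proposition}

\begin{proof}
In (1) the prime $p$ is odd. If it does not divide $d$, apply Proposition \ref{diff}(3). Otherwise $(p,1,\dots,1)$ is a common factor. By (V) and the Atiyah--Hirzebruch spectral sequence, the class $\tilde\Delta_{(p)}$ of Lemma \ref{factor} comes from $(\pi^S_{2n})_{(p)}$ on the bottom cell. This group is killed by $p$, and $(\theta_\be)_*$ has degree $p$ on the bottom cell. So $\Delta_{(p)}=0$.

For (2) we argue as in \cite{Kreck}. By (\ref{compose}), the section $\theta_\bd$ has $v_p(d)$ factors of the form $\theta_p(L^m)$. Each induces a map of Thom spectra which is zero in mod $p$ homology. So $[X_n(\bd)]$ has filtration at least $v_p(d)$, and so does $[X_n(\bd')]$. The same bound holds for $\sigma_d$, because $\sigma_2$ has zero Hurewicz image modulo $2$.

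In (3), the class $\tilde\Delta_{(p)}$ has filtration at least $2$ by Lemma \ref{ext} and (V)(i). The map $(\theta_\be)_*$ raises filtration by at least $v_p(e)$.
\end{proof}

\section{Valuations of the degrees}\label{sec:val}

In this section we show that the valuations can differ at $p$ only when $v_p(d)$ is large. We write $v=v_p$ and $j=j_p$.

\begin{proposition}\label{val}
Suppose that the valuations do not agree at $p$. Then $v(d)\ge2j+2$. If equality holds and $(p,j)$ is $(2,4)$ or $(3,2)$, then the non-zero valuations of the two multidegrees are $(j,j+2)$ and $(j+1,j+1)$.
\end{proposition}

\begin{proof}
Put
\[
c_a=\#\{i:v(d_i)=a\}-\#\{i:v(d_i')=a\},
\]
and let $l$ be the least index with $c_l\ne0$. By symmetry we may assume that $c_l>0$. In Steps 1 to 3 we prove that
\begin{equation}\label{div}
p^{\,r}\ \text{divides}\ c_l\qquad\text{if } r=j-l\ge1 .
\end{equation}
Note that in this case $p^{j-1}(p-1)\le n$.

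\vspace{2mm}
\nin{\bf Step 1.} A congruence.

Let $f=\sum_{i>0}f_it^i$ be an even integer-valued polynomial of degree at most $n$, and put
\[
F(t)=\sum_i\frac{f_i}{g^i-1}\,t^i .
\]
Then $F$ is even and $F(gt)-F(t)=f(t)$. By continuity, the class of $F(t)$ in $\QQ_p/\ZZ_p$, for $t\in\ZZ_p$, depends only on $v(t)$. By (\ref{moments}) we have $\sum F(d_i)=\sum F(d_i')$. Therefore
\begin{equation}\label{cong}
\sum_{a\ge l}c_aF(p^a)\in\ZZ_p .
\end{equation}

\vspace{2mm}
\nin{\bf Step 2.} Proof of (\ref{div}) for odd $p$.

Here $v(g^i-1)$ equals $1+v(i)$ if $p-1$ divides $i$, and is zero otherwise. Put $e=(p-1)p^{r-1}$ and $f=P^e$, where
\[
P(t)=\binom{t+(p^l-1)/2}{p^l}=\frac{t}{(p^l)!}\prod_{i=1}^{(p^l-1)/2}(t^2-i^2).
\]
Then $f$ is even of degree $p^{j-1}(p-1)\le n$. We have
\[
P(p^ls)=u\,s\prod_i\bigl(1-(p^l/i)^2s^2\bigr),
\]
where $u^{-1}=\pm\binom{p^l-1}{(p^l-1)/2}$ is a $p$-adic unit and each $p^l/i$ lies in $p\ZZ_p$. Hence
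\[
f(p^ls)=u^es^e\sum_{h\ge0}\phi_hs^h,\qquad\phi_0=1,\qquad v(\phi_h)\ge\max(h,r)\ \text{ for } h\ge1,
\]
and
\[
F(p^a)=u^e\sum_{h\ge0}\frac{\phi_h\,p^{(a-l)(e+h)}}{g^{e+h}-1}.
\]
For $a>l$ all terms are integral, since $i\ge1+v(i)$ for $i\ge1$.

For $a=l$ the term with $h=0$ has valuation $-r$, and we claim that the other terms are integral. This is clear unless $p-1$ divides $e+h$ and $b=v(e+h)\ge r$. In that case $h\ge(p-1)(p^b-p^{b-1})\ge b+1$, which is enough. Now (\ref{cong}) gives (\ref{div}).

\vspace{2mm}
\nin{\bf Step 3.} Proof of (\ref{div}) for $p=2$.

Here $j\ge3$ and $v(g^{2i}-1)=3+v(i)$. The even polynomial
\[
P_m(t)=\binom{t+m}{2m}+\binom{t+m-1}{2m}=\frac{2}{(2m)!}\prod_{i=0}^{m-1}(t^2-i^2)
\]
is integer-valued. If $m$ is a power of $2$, then
\[
P_m(ms)=u\,s^2\prod_{i=1}^{m-1}\bigl(1-(m/i)^2s^2\bigr),
\]
where $u=\pm2/\binom{2m}{m}$ is a $2$-adic unit and each $(m/i)^2$ lies in $4\ZZ_2$.

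If $r=1$, take $f=P_{2^{l-1}}$, which has degree $2^{j-1}\le n$. Then
\[
F(2^a)=u\sum_{h\ge0}\frac{\phi_h\,4^{(a-l+1)(1+h)}}{g^{2(1+h)}-1},\qquad\phi_0=1,\qquad v(\phi_h)\ge2h .
\]
The term with $a=l$ and $h=0$ has valuation $-1$, and all other terms with $a\ge l$ are integral. So $c_l$ is even.

If $r\ge2$, put $e=2^{r-2}$ and $f=(P_{2^l})^e$, which again has degree $2^{j-1}$. Then
\[
F(2^a)=u^e\sum_{h\ge0}\frac{\phi_h\,4^{(a-l)(e+h)}}{g^{2(e+h)}-1},\qquad\phi_0=1,\qquad v(\phi_h)\ge\max(2h,r)\ \text{ for } h\ge1 .
\]
For $a>l$ all terms have valuation at least $-1$. For $a=l$ the term with $h=0$ has valuation $-(r+1)\le-3$. For $a=l$ and $h\ge1$, put $b=v(e+h)$. If $b\le r-2$, the term has valuation at least $-1$. If $b\ge r-1$, then $2h\ge2^b$ and the term has valuation at least $2^b-3-b\ge-2$. Thus $v(F(2^l))=-(r+1)$. By (\ref{cong}) we have $c_lF(2^l)\in\frac12\ZZ_2$, which proves (\ref{div}).

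\vspace{2mm}
\nin{\bf Step 4.} The estimate.

Delete from the two lists of valuations the entries which they have in common, counted with multiplicity. The remaining lists have the same length and the same sum. The first contains $l$ exactly $c_l$ times, and all entries of the second exceed $l$. As the sums are equal, the length is at least $c_l+1$. So
\begin{equation}\label{bound}
v(d)\ge(c_l+1)(l+1).
\end{equation}
If $l\ge j$, this is at least $2j+2$. If $1\le l<j$, then (\ref{div}) gives
\[
v(d)-(2j+2)\ge(p^r-1)(l+1)-2r\ge0 .
\]
If $0=l<j$, then $v(d)\ge p^j+1\ge2j+2$, where we use $j\ge3$ for $p=2$.

For $(p,j)=(2,4)$, the lower bounds for $l=0,1,2,3$ are $17,18,15,12$. For $(p,j)=(3,2)$, those for $l=0,1$ are $10,8$. So in these cases $v(d)=2j+2$ forces $l=j$. The second remaining list is then $(j+1,j+1)$, the first is $(j,j+2)$, and all deleted entries are zero.
\end{proof}

\section{Sullivan data and diffeomorphism type}\label{sec:main}

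The group $\pi_{2n}(W^{\nu_W})$ is finitely generated. By Proposition \ref{diff}(2), the two complete intersections are therefore diffeomorphic if $\Delta_{(p)}=0$ for every prime $p$. By Proposition \ref{filt}(1), only the primes with $p(p-1)\le n$ have to be considered.

\begin{theorem}\label{all}
Suppose that every prime $p$ with $p(p-1)\le n$ satisfies one of the conditions {\rm(a)}, {\rm(b)}, {\rm(c)} of the Main Theorem. Then $X_n(\bd)$ and $X_n(\bd')$ are diffeomorphic. This applies for all $n\ge4$ if $d$ is not divisible by the sixth power of a prime.
\end{theorem}

\begin{proof}
Under (a), Proposition \ref{diff}(3) gives $\Delta_{(p)}=0$. By Proposition \ref{val}, (b) implies (a). Under (c), the filtration of $\Delta_{(p)}$ exceeds $(n+1)/(p-1)$ by Proposition \ref{filt}(2). Then $\Delta_{(p)}=0$ by Lemma \ref{ext} and (V)(ii).

Finally, $p(p-1)\le n$ means that $j_p\ge2$. So (b) holds whenever $v_p(d)\le5$.
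\end{proof}

\begin{theorem}\label{eleven}
If $4\le n\le11$, then $X_n(\bd)$ and $X_n(\bd')$ are diffeomorphic.
\end{theorem}

\begin{proof}
We have to consider $p=2$, and also $p=3$ when $n\ge6$. By Proposition \ref{diff}(3) we may assume that the valuations do not agree at $p$. In each case we bound the filtration of $\Delta_{(p)}$ by Propositions \ref{filt} and \ref{val}, and then apply Lemma \ref{ext}.

\vspace{2mm}
\nin{\bf Case 1.} $p=2$ and $n\le7$. Here $j_2=3$, so $v_2(d)\ge8$. The filtration is at least $8$, and $\Delta_{(2)}=0$ by (V)(iii).

\vspace{2mm}
\nin{\bf Case 2.} $p=2$ and $8\le n\le11$. Here $j_2=4$. Either $v_2(d)\ge11$, or the non-zero valuations are $(4,6)$ and $(5,5)$. In the latter case $(2^4,2^5,1,\dots,1)$ is a common factor. In both cases the filtration is at least $11$, and $\Delta_{(2)}=0$ by (V)(iv).

\vspace{2mm}
\nin{\bf Case 3.} $p=3$ and $6\le n\le11$. Here $j_3=2$. Either $v_3(d)\ge7$, or the non-zero valuations are $(2,4)$ and $(3,3)$. In the latter case $(3^2,3^3,1,\dots,1)$ is a common factor. In both cases the filtration is at least $7>(n+1)/2$, and $\Delta_{(3)}=0$ by (V)(ii).
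\end{proof}

\section{Final remarks}\label{sec:final}

\begin{remark}
Theorem \ref{all} produces diffeomorphisms in every dimension $n\ge4$ to which the theorem of Kreck and Traving does not apply. We use a counting argument of the kind introduced by Libgober and Wood \cite{LW}.

For large $k$, choose $2k$ distinct odd primes less than $k^2$. Each way of grouping them into pairs gives a multidegree of length $k$. These $(2k-1)!!$ multidegrees are distinct, and they have the same odd square-free total degree $d$. For fixed $n$, the vector of power sums $\bigl(\sum_i d_i^{\,r}\bigr)_{1\le r\le n}$ takes a number of values that is bounded by a polynomial in $k$. Together with $d$ and $k$, this vector determines the Sullivan data. So there are arbitrarily large families of distinct multidegrees, with one odd square-free total degree, whose complete intersections are all diffeomorphic.
\end{remark}

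\begin{remark}
The proof of Theorem \ref{units} depends on the fact that $\theta_u$ is invertible at $p$ when $u$ is prime to $p$. This is what places the comparison in the group $U(\CP^n)$. When the valuations differ, one has to compare products of the non-invertible sections $\theta_p(L^{p^a})$, and for these we have only the filtration bounds of Proposition \ref{filt}. The first dimension in which they do not suffice is $n=12$, at the prime $2$. By Theorem \ref{all}, a counterexample to the conjecture would need a prime $p$ with $p(p-1)\le n$ at which the valuations differ and
\[
2j_p+2\le v_p(d)\le\frac{n+1}{p-1}.
\]
\end{remark}

\begin{thebibliography}{99}

\bibitem{Adams} J. F. Adams, \emph{On the groups $J(X)$, I}, Topology {\bf 2} (1963), 181--195.

\bibitem{At} M. F. Atiyah, \emph{Thom complexes}, Proc. London Math. Soc. (3) {\bf 11} (1961), 291--310.

\bibitem{Bar} D. Baraglia, \emph{The alpha invariant of complete intersections}, preprint, 2020.

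\bibitem{BV} J. M. Boardman and R. M. Vogt, \emph{Homotopy invariant algebraic structures on topological spaces}, Lecture Notes in Math. 347, Springer, 1973.

\bibitem{BM} G. Brumfiel and I. Madsen, \emph{Evaluation of the transfer and the universal surgery classes}, Invent. Math. {\bf 32} (1976), 133--169.

\bibitem{CN} D. Crowley and Cs. Nagy, \emph{The smooth classification of 4-dimensional complete intersections}, Geom. Topol. {\bf 29} (2025), 269--311.

\bibitem{tD} T. tom Dieck, \emph{Transformation groups and representation theory}, Lecture Notes in Math. 766, Springer, 1979.

\bibitem{FK} F. Fang and S. Klaus, \emph{Topological classification of 4-dimensional complete intersections}, Manuscripta Math. {\bf 90} (1996), 139--147.

\bibitem{FW} F. Fang and J. Wang, \emph{Homeomorphism classification of complex projective complete intersections of dimensions 5, 6 and 7}, Math. Z. {\bf 266} (2010), 719--746.

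\bibitem{Fr} E. M. Friedlander, \emph{The infinite loop Adams conjecture via classification theorems for $\mathcal F$-spaces}, Math. Proc. Cambridge Philos. Soc. {\bf 87} (1980), 109--150.

\bibitem{Fujii} M. Fujii, \emph{$K_O$-groups of projective spaces}, Osaka J. Math. {\bf 4} (1967), 141--149.

\bibitem{Jupp} P. E. Jupp, \emph{Classification of certain 6-manifolds}, Proc. Cambridge Philos. Soc. {\bf 73} (1973), 293--300.

\bibitem{Kreck} M. Kreck, \emph{Surgery and duality}, Ann. of Math. (2) {\bf 149} (1999), 707--754.

\bibitem{LW} A. S. Libgober and J. W. Wood, \emph{Differentiable structures on complete intersections, I}, Topology {\bf 21} (1982), 469--482.

\bibitem{Rav} D. C. Ravenel, \emph{Complex cobordism and stable homotopy groups of spheres}, second edition, AMS Chelsea, 2004.

\bibitem{Stong} R. E. Stong, \emph{Notes on cobordism theory}, Princeton University Press, 1968.

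\bibitem{Sul} D. Sullivan, \emph{Genetics of homotopy theory and the Adams conjecture}, Ann. of Math. (2) {\bf 100} (1974), 1--79.

\bibitem{Traving} C. Traving, \emph{Zur Diffeomorphieklassifikation vollst\"andiger Durchschnitte}, Diplomarbeit, Mainz, 1985.

\bibitem{Wall} C. T. C. Wall, \emph{Classification problems in differential topology, V. On certain 6-manifolds}, Invent. Math. {\bf 1} (1966), 355--374.

\bibitem{Wang} B.-L. Wang, \emph{Geometric cycles, index theory and twisted K-homology}, J. Noncommut. Geom. {\bf 2} (2008), 497--552.

\end{thebibliography}

\end{document}
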